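# Sharpness of the phase transition for the vacant set of branching interlacements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that percolation of the vacant set of branching interlacements on $\mathbb Z^d$ has a sharp phase transition in every dimension $d\ge5$. Connection probabilities decay stretched-exponentially throughout the subcritical phase, and disconnection probabilities do so throughout the supercritical phase. The main tool is a two-sided stochastic comparison with finite-range Poisson soups of subcritical trees.

## 1. Introduction

Let $d\ge5$. Let $\mu\neq\delta_1$ be an offspring law with mean one and a finite exponential moment. Consider the branching random walk with offspring law $\mu$ and simple random walk steps, and let $G$ be the Green function of simple random walk. Zhu [Z1] proved that the branching capacity of a finite set $K\subset\mathbb Z^d$ satisfies
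$$\mathrm{BCap}(K)=\lim_{x\to\infty}\frac{\mathbb P(\text{the branching random walk from }x\text{ visits }K)}{G(0,x)}.\tag{1.1}$$
The vacant set $V^u$ of branching interlacements at level $u$ is characterized by
$$\mathbb P(K\subset V^u)=e^{-u\,\mathrm{BCap}(K)}\quad\text{for all finite }K .$$
The model was introduced by Angel, Ráth and Zhu for geometric $\mu$, and by Zhu [Z2] in general. Its correlations decay only like $|x|^{4-d}$. Set
$$u_*=\sup\{u:\ \mathbb P(0\leftrightarrow\infty\text{ in }V^u)>0\}.$$

**Previous results.** Procaccia and Zhang [PZ] proved, for geometric $\mu$, that any two occupied points are joined by at most $\lceil d/4\rceil$ trees. Vanhaelewyn [V] extended this to other offspring laws and to $k$ points. The best result on the vacant set is due to Schapira [S], who proved a covariance inequality and showed that $0<u_*<\infty$. To my knowledge, sharpness was open in every dimension, on both sides of $u_*$. For ordinary random interlacements it was a long-standing problem, solved in three papers by Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira [DGRST].

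Write $|\cdot|$ for the sup norm, $B(x,r)=\{y:|y-x|\le r\}$, $\partial B(x,r)=\{y:|y-x|=r\}$ and $B_r=B(0,r)$.

**Theorem 1.** *For every $u>0$ with $u\ne u_*$ there are $c,C>0$ such that, for all $N\ge1$:*

*(a) if $u>u_*$, then $\mathbb P(0\leftrightarrow\partial B_N\text{ in }V^u)\le Ce^{-N^c}$;*

*(b) if $u<u_*$, then $\mathbb P(B_N\not\leftrightarrow\infty\text{ in }V^u)\le Ce^{-N^c}$.*

We do not determine the optimal exponents, nor do we prove the analogue of the local uniqueness estimate in [DGRST].

**Method.** The overall plan comes from [DGRS, DGRST]: assume that an intermediate phase exists, and interpolate inside it to a finite-range model. Two new ingredients carry it out here.

1. We approximate $V^u$ by soups of subcritical trees and differentiate in the killing rate. Lowering this rate grafts new trees onto leaves. Leaves are evenly spread, so grafting is almost cancelled by lowering the density of roots. This gives a comparison in both directions (Theorem 2).
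2. The comparison leaves rare defects. We remove them at polynomial cost using only the Harris and Poincaré inequalities (Lemma 8), with no path surgery.

**Conventions.** All levels are at most a fixed, arbitrary number $U$. Constants $c,C$ may depend on $d,\mu,U$ and on levels fixed in a statement. The scale $L\geq 2$ is always a power of $2$. A quantity is *negligible*, written $\mathrm{neg}$, if its absolute value is at most $e^{-L^c}$ for large $L$.

The transition operator of simple random walk is $P$, and $\preceq$ denotes stochastic domination. A *crossing event* is a family of sets
$$\mathcal C(a,N)=\{O\subset\mathbb Z^d:\ B_a\leftrightarrow\partial B_N\text{ in }O\},\qquad 0\le a\le N.$$
We let $Z(r,\zeta)$ be the union of the boxes $B(x,r)$ over the points $x$ of a Poisson process of intensity $\zeta$ per site. It is always independent of everything else.

For Poisson processes we use the Mecke formula, the formula for derivatives in the intensity, and the Harris and Poincaré inequalities; see [LP].

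## 2. Soups of subcritical trees

For $0\le m\le1/2$ let $\mu_m=(1-m)\mu+m\delta_0$. Let $\mathbf P^m_x$ be the law of the branching random walk $T$ from $x$ with offspring law $\mu_m$. Equivalently, each vertex of the critical tree is *sterilized* independently with probability $m$.

Write $|T|$ for the number of vertices, $h(T)$ for the height, and $S_a$ for the position of a vertex $a$. In set operations, $T$ stands for its range. Moment computations and Kolmogorov's estimate $\mathbf P^0(h\ge j)\asymp1/j$ give
$$\mathbf E^m|T|=\frac1m,\qquad \mathbf E^m|T|^2\le\frac C{m^3},\qquad \frac cj(1-m)^j\le\mathbf P^m(h\ge j)\le(1-m)^j,\qquad \mathbf P^m(|T|\ge j)\le\frac C{\sqrt j}.\tag{2.1}$$

Define
$$\nu_{m,R}=m\sum_x\mathbf P^m_x(\,\cdot\,;h\le R).$$
Let $I_L^u$ be the union of the ranges in a Poisson process of intensity $u\nu_{1/L,L^2}$, and let $V^u_L=\mathbb Z^d\setminus I^u_L$. These trees have diameter at most $2L^2$, so $V_L^u$ has finite range of dependence. Put
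$$\rho_L=12L^2,\qquad\eta_L=L^{-1/200}.$$

**Theorem 2.** *There is $c>0$ such that the following holds for large $L$, with $Z=Z(\rho_L,e^{-L^c})$. If $\{L',L''\}=\{L,2L\}$, in either order, then*
$$I_{L'}^u\setminus Z\ \preceq\ I_{L''}^{\,u+3L^{-1/100}}\cup Z .$$

**Corollary 3.** *For large $L$, all $N\ge1$, and every increasing event $E$ depending on $B_N$,*
$$\mathbb P(V^{u+\eta_L}\in E)\le\mathbb P(V^u_L\in E)+N^de^{-L^c},\qquad \mathbb P(V_L^{u+\eta_L}\in E)\le\mathbb P(V^u\in E)+N^de^{-L^c}.$$

Both are proved in Section 3. We first need two lemmas. Let $g$ be the generating function of $\mu$.

**Lemma 4.** *As $L\to\infty$, the finite-dimensional laws of $V^u_L$ converge to those of $V^u$.*

*Proof.* Fix a finite set $K$ and let $p_m(x)=\mathbf P^m_x(T\cap K\ne\emptyset)$. For $m=1/L$, the height restriction changes the mass of trees meeting $K$ by at most $m|K|\,\mathbf E^m[|T|;h>L^2]$. This tends to $0$ by (2.1). By inclusion–exclusion, it therefore suffices to show that $m\sum_xp_m(x)\to\mathrm{BCap}(K)$.

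Let $e_m=p_m-(1-m)Pp_m$, so that $m\sum p_m=\sum e_m$ for $m>0$. Outside $K$ we have $p_m=(1-m)(1-g(1-Pp_m))$, and hence $|e_m|\le C(Pp_m)^2$. Since $p_m\le G1_K$, we get
$$|e_m(x)|\le C_K(1+|x|)^{4-2d}\quad\text{for all }m\ge 0.$$
This is summable because $d\ge5$. As $p_m\uparrow p_0$, it follows that $\sum e_m\to\sum e_0$.

The function $p_0-Ge_0$ is harmonic and vanishes at infinity, so $p_0=Ge_0$. The bound on $e_0$ gives $Ge_0(x)/G(0,x)\to\sum e_0$. Now use (1.1). ∎

**Lemma 5.** *Consider a Poisson process of trees of intensity at most $Um\sum_x\mathbf P^m_x$. Let $\ell(y)$ be the total number of leaves at $y$. Uniformly in $m$, for all $k\ge0$ and $t>0$,*
$$\mathbb P\big(|P^k\ell(y)-\mathbb EP^k\ell(y)|>t\big)\le2\exp\big(-c\sqrt{k+1}\,\min(t,t^2)\big).$$

*Proof.* Let $\Lambda=(k+1)^{(d-4)/2}$ and $\lambda=c_0\Lambda$, with $c_0$ small. Let $\varphi=\lambda P^k(\cdot,y)$ and $\gamma(x)=(\sqrt{k+1}+|x-y|)^{2-d}$. The standard Gaussian and Green function bounds give
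$$G\varphi\le C\lambda\gamma,\qquad P\gamma\le C\gamma,\qquad \sum\gamma^2\le C/\Lambda,\qquad G(\gamma^2)\le C\gamma/\Lambda .$$
Let $w_j(x)=\mathbf E^m_x\exp(\sum_a\varphi(S_a))-1$, where the sum is over generations less than $j$. As long as $\varphi$ and $w_j$ are below a small constant, the branching property and the exponential moment give
$$w_{j+1}\le C_1\varphi+(1-m)Pw_j+C_1(Pw_j)^2.\tag{2.2}$$

Put $W=C_1G(\varphi+\lambda\Lambda\gamma^2)$, so that $W\le C\lambda\gamma$. If $c_0$ is small, then $\varphi$ and $W$ are small and $(PW)^2\le\lambda\Lambda\gamma^2$. By induction, $w_j\le W$ for all $j$. Summing (2.2) over space and using $w_j\le w_{j+1}$, we obtain
$$m\sum w_j\le C\lambda+C\lambda^2/\Lambda\le C\lambda.$$

Let $Y(T)$ be the sum of $\varphi(S_a)$ over the leaves of $T$. We have shown that the integral of $e^Y-1$ against the intensity is at most $C\lambda$. For $|\theta|\le1$ we have $e^{\theta Y}-1-\theta Y\le\theta^2(e^Y-1)$. The probability in the lemma is therefore at most $2\exp(-\theta\lambda t+C\theta^2\lambda)$ for every $\theta\in[0,1]$. Optimize over $\theta$. ∎

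## 3. Proof of the comparison theorem

In this section $L$ is large, $m\in[\frac1{2L},\frac1L]$, and
$$R=4L^2,\qquad s=\lfloor L^{1/4}\rfloor,\qquad k=\lfloor L^{1/16}\rfloor,\qquad b=L^{1/32},\qquad\delta=L^{-1/100}.$$
Let $J(m,u)$ be the union of the ranges in a Poisson process of intensity $u\nu_{m,R}$. Let the *dust* $D(t)$ be the same for an independent process of intensity $t\sigma$, where
$$\sigma=\sum_x\mathbf P^0_x(\,\cdot\,;|T|<s).$$
Since $ms\to0$,
$$\tfrac12\mathbf P^0_x\le\mathbf P^m_x\le2\mathbf P^0_x\quad\text{on }\{|T|<s\}.\tag{3.1}$$

Write $X\sqsubseteq Y$ if $X\setminus Z\preceq Y\cup Z$ for $Z=Z(3R,\zeta)$ and some negligible $\zeta$. This relation is preserved by taking the union of both sides with an independent set. It is also transitive, with the values of $\zeta$ adding up, because $(Y\cup Z_1)\setminus Z_2\subset(Y\setminus Z_2)\cup Z_1$.

**Lemma 6.** *If $\{m,m'\}=\{\frac1L,\frac1{2L}\}$, then $J(m,u)\sqsubseteq J(m',u+2\delta)\cup D(b/L)$.*

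*Proof.* Let $f_0$ be the indicator of an increasing event depending on finitely many sites. Take independent sets $J=J(m,u)$, $D=D(t)$, $Z=Z(3R,\zeta)$ and $Z'=Z(3R,\zeta')$, and put
$$f(X)=f_0\big((X\cup D\cup Z)\setminus Z'\big),\qquad \Phi(m,u,t,\zeta,\zeta')=\mathbb Ef(J).$$
All estimates below are uniform in $f_0$. Define
$$\chi(y)=f(J\cup B(y,3R))-f(J\setminus B(y,3R)),\qquad \Pi=\sum_y\mathbb E\chi(y),$$
$$v(y)=\mathbf E^m_y\big[f(J\cup T)-f(J);\,h(T)\le R\big].$$
The random functions $v$ and $\chi$ have finite support, and $0\le v\le\chi$. Split $v=v_0+v_1$ according to whether $|T|<s$ or $|T|\ge s$. Differentiating in the Poisson intensities and using (3.1), we get
$$\partial_u\Phi=m\,\mathbb E\langle1,v\rangle,\qquad \mathbb E\langle1,v_0\rangle\le2\partial_t\Phi,\qquad \Pi\le\partial_\zeta\Phi-\partial_{\zeta'}\Phi,\tag{3.2}$$
where $\langle\cdot,\cdot\rangle$ is the inner product on $\mathbb Z^d$.

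*Step 1: the derivative in $m$.* Let $\beta=1/((1-m)\mu_m(0))$. Let $A(y)$ be $\beta$ times the number of leaves at $y$ in the trees forming $J$. We claim that
$$\partial_m\Phi=\mathbb E\langle u-A,v\rangle+\mathrm{neg}\cdot\Pi.\tag{3.3}$$

Let $F(T)=\mathbb E[f(J\cup T)-f(J)]$ and $F_R(T)=F(T)1_{h(T)\le R}$. With $F$ held fixed under the derivative,
$$\partial_m\Phi=u\sum_x\mathbf E^m_xF_R+um\sum_x\partial_m\mathbf E^m_xF_R .$$
The first term is $\mathbb E\langle u,v\rangle$. For the second, Russo's formula in the sterilization variables gives
$$\partial_m\mathbf E_x^mF_R=-\beta\,\mathbf E^m_x\sum_{a\text{ leaf of }T}\ \int\big[F_R(T\circ_aT')-F_R(T)\big]\,\mathbf P^m_{S_a}(dT'),$$
where $T\circ_aT'$ is $T$ with $T'$ grafted at $a$. The factor $\beta$ is the product of three terms:

- $1/m$, from writing Russo's formula as a sum over sterilized vertices;
- $m/\mu_m(0)$, the conditional probability given $T$ that a leaf was sterilized;
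- $1/(1-m)$, because the bracket vanishes when the root of $T'$ is sterilized.

Replace the bracket by $[F(T\cup T')-F(T)]1_{h(T)\le R,\,h(T')\le R}$. This changes it only if $h(T)\le R<h(T\circ_aT')$, and then by at most $\mathbb E\chi(x)$. By (2.1), the expected number of such leaves is at most $(R+1)(1-m)^R$, which is negligible. After the replacement, the Mecke formula identifies the second term as $-\mathbb E\langle A,v\rangle$. This proves (3.3).

*Step 2: smoothness of $v_1$.* Let $q=\mathbf P^m(|T|\ge s)$, so $q\le CL^{-1/8}$. Let $E_k$ be the event that some vertex of generation $k$ has a subtree of size at least $s$. Put $\vartheta=\mathbf P^m(E_k)/q\le1$.

The size of generation $k$ has mean $(1-m)^k$ and second factorial moment at most $Ck$. Bonferroni's inequality thus gives
$$1-\vartheta\le km+Ckq\le CL^{-1/16}.$$

On $E_k$, let $T^*$ be the first such subtree in lexicographic order. Under $\mathbf P^m_y(\cdot\mid E_k)$, its root has law $P^k(y,\cdot)$, and it is a tree conditioned to have size at least $s$. Since $T^*\subset T$ and $f$ is increasing,
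$$v_1\ge\vartheta P^kv_1-e,\qquad\text{where } e=\mathbf P^m(h>R)\,\chi.$$
So $\psi=v_1-\vartheta P^kv_1+e$ satisfies $0\le\psi\le2\chi$ and $\langle1,\psi\rangle=(1-\vartheta)\langle1,v_1\rangle+\langle1,e\rangle$. By the symmetry of $P$,
$$|\langle u-A,v\rangle|\le\langle|u-A|,\,v_0+\psi+e\rangle+\langle|P^k(u-A)|,\,v_1\rangle.\tag{3.4}$$

*Step 3: concentration.* A tree has $\mu_m(0)/m$ leaves on average, so $\mathbb EA(y)=u+O(1/L)$ by (2.1). As $\delta^2\sqrt k\ge L^c$, Lemma 5 shows that
$$\mathbb E\big(|u-A(y)|-b\big)_+\qquad\text{and}\qquad\mathbb E\big(|P^k(u-A)(y)|-\delta\big)_+$$
are negligible.

Both $A(y)$ and $P^kA(y)$ depend only on the trees of $J$ rooted in $B(y,2R)$. These trees stay in $B(y,3R)$, so they are independent of $\chi(y)$. Also $v_0+\psi+e\le4\chi$, $v_1\le\chi$ and $b(1-\vartheta)\le\delta$. Hence (3.3) and (3.4) give
$$|\partial_m\Phi|\le b\,\mathbb E\langle1,v_0\rangle+2\delta\,\mathbb E\langle1,v\rangle+\mathrm{neg}\cdot\Pi.$$
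By (3.2), there is a negligible $\zeta_0$ such that
$$\frac1{2L}|\partial_m\Phi|\le\frac bL\,\partial_t\Phi+2\delta\,\partial_u\Phi+\zeta_0(\partial_\zeta\Phi-\partial_{\zeta'}\Phi).$$
Thus $\Phi$ is nondecreasing along the segment from $(m,u,0,0,\zeta_0)$ to $(m',u+2\delta,b/L,\zeta_0,0)$. This is the assertion. ∎

**Lemma 7.** *We have $D(b/L)\sqsubseteq J(m,\delta)$.*

*Proof.* Tile $\mathbb Z^d$ by cubes $Q$ of side $R$. Let $D_Q$ and $J_Q$ be the parts of the two sets formed by trees rooted in $Q$. We first construct a coupling in which $D_Q\subset J_Q$ except with negligible probability. We use the soft local times of Popov and Teixeira [PT].

We may drop the height restriction on $J_Q$, since this changes it with negligible probability. Its trees then form a finite forest. Let $\mathcal A$ be the set of vertices whose generation is a multiple of $2s$. Process these vertices in order of generation, revealing for each one the next $2s$ generations of its descendants.

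For $a\in\mathcal A$, consider its first descendant $s$ generations later. If this descendant exists and its subtree has size less than $s$, call that subtree the *output* of $a$. Otherwise the output is a symbol $\dagger$. By (2.1) and (3.1), given the past, the output equals a tree $\tau$ with $|\tau|<s$ and root $y$ with probability $g_a(\tau)\sigma(\tau)$, where
$$g_a(\tau)\ge cs^{-1}P^s(S_a,y).$$

We generate the outputs as follows. Give each $\tau$ an independent Poisson clock of rate $\sigma(\tau)$, and give $\dagger$ a clock of rate $1$. To process $a$, run clock $\tau$ at speed $g_a(\tau)$, and run clock $\dagger$ at speed equal to the probability of $\dagger$. Stop at the first ring, which selects the output. Then sample the rest of the $2s$ generations conditionally on this output.

By memorylessness, the forest has the correct law, and the waiting times $\xi_a$ are independent standard exponentials, independent of the forest. At the end, the clock of a tree rooted at $y$ has advanced by at least $cY(y)/s$, where
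$$Y(y)=\sum_{a\in\mathcal A}\xi_aP^s(S_a,y).$$

Fix $y\in Q$. By symmetry, a walk from $y$ is in $Q$ at any given time up to $L$ with probability at least $2^{-d}$. Hence
$$\mathbb EY(y)=\delta m\sum_{j\ge0}(1-m)^{2sj}\sum_{x\in Q}P^{(2j+1)s}(x,y)\ge c\delta/s.$$
To bound the variance, let $H_i(z)=\sum_{j:\,2sj\ge i}P^{2sj-i+s}(z,y)$. Since $d\ge5$,
$$\sum_zH_i(z)^2\le C\sum_{j,j'\ge0}\big(s(1+j+j')\big)^{-d/2}\le Cs^{-d/2}.$$
Decompose pairs of vertices of one tree according to the generation $i$ and position $z$ of their last common ancestor. This gives
$$\operatorname{Var}Y(y)\le C\delta m\sum_i(1-m)^i\sum_zH_i(z)^2\le C\delta s^{-d/2}.$$

A sum $Y$ of nonnegative terms over a Poisson process satisfies $\mathbb P(Y\le\mathbb EY/2)\le\exp(-(\mathbb EY)^2/(8\operatorname{Var}Y))$. Here the bound is $\exp(-c\delta s^{(d-4)/2})$, which is negligible.

So, except with negligible probability, all clocks of trees rooted in $Q$ advance by at least $c\delta/s^2\ge b/L$. The trees rooted in $Q$ whose clocks ring by time $b/L$ form a copy of $D_Q$, and each of them is then an output. This gives the coupling.

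Let $p$ bound its failure probability. Pick $x_Q\in Q$ and let $B=B(x_Q,3R)$, which contains $D_Q$ and $J_Q$. For every increasing family $E$ of subsets of $B$,
$$(1-p)\mathbb P(D_Q\in E)\le(1-p)\mathbb P(J_Q\in E)+p.$$
So $D_Q$, erased with probability $p$, is dominated by $J_Q$, replaced by $B$ with probability $p$. Choose $\zeta$ with $1-e^{-\zeta}=p$ and take the union over the independent tiles. ∎

*Proof of Theorem 2.* Lemmas 6 and 7 give $J(m,u)\sqsubseteq J(m',u+3\delta)$. We have $J(\frac1{2L},u)=I^u_{2L}$. We also have $I_L^u\subset J(\frac1L,u)\sqsubseteq I^u_L$, because the extra trees have negligible intensity. Finally, $3R=\rho_L$. ∎

*Proof of Corollary 3.* Apply Theorem 2 at the scales $L,2L,4L,\dots$. The level increments sum to less than $\eta_L$. The probabilities that the sets $Z$ meet $B_N$ sum to at most $N^de^{-L^c}$. Pass to the limit using Lemma 4. ∎

## 4. Absorbing rare boxes

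**Lemma 8.** *Fix $L$, integers $r<M$ with $M\ge L^2$, and $0<\varepsilon<u$. Let $\alpha>0$,*
$$\zeta\le\frac{\varepsilon\alpha}{U(5M)^{3d}},$$
*and $\mathcal C=\mathcal C(a,N)$.*

*(i) Suppose that $\mathbb P(x\leftrightarrow y\text{ in }V^u_L\cap B_M)\ge\alpha$ for all $x,y\in B_{r+1}$. Then, for any independent random set $W$,*
$$\mathbb P(V_L^u\cup W\cup Z(r,\zeta)\in\mathcal C)\le\mathbb P(V_L^{u-\varepsilon}\cup W\in\mathcal C).$$

*(ii) Suppose that $\mathbb P(V_L^u\notin\mathcal C(r,M))\ge\alpha$ and $N-a\ge2M$. Then*
$$\mathbb P(V_L^u\setminus Z(r,\zeta)\in\mathcal C)\ge\mathbb P(V_L^{u+\varepsilon}\in\mathcal C).$$

*Proof.* We start with a general inequality for the soup at a level $u'$. Let $E$, $F_z$ and $H_z$, for $z\in\mathbb Z^d$, be events that are all increasing or all decreasing in the soup. The events $E$ and $F_z$ may also depend on independent randomness, and $E$ is local. Assume that

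- $F_z\cap H_z\subset E$;
- $H_z$ depends only on the trees meeting $B(z,M)$, and $\mathbb P(H_z)\ge\alpha$.

Let $\mathcal F_z$ be generated by the remaining trees and the independent randomness. Two applications of the Harris inequality give
$$\mathbb P(F_z\setminus E\mid\mathcal F_z)\le\mathbb P(F_z\mid\mathcal F_z)\,\mathbb P(E^c\mid\mathcal F_z)\le\alpha^{-1}\mathbb P(E\mid\mathcal F_z)\,\mathbb P(E^c\mid\mathcal F_z).$$
The last product is the conditional variance of $1_E$. By the Poincaré inequality, its mean is at most
$$u'\int_{T\cap B(z,M)\ne\emptyset}\mathbb P(\text{adding }T\text{ changes }1_E)\,\nu_{1/L,L^2}(dT).$$
The same integral over all trees equals $|\partial_{u'}\mathbb P(E)|$. Each tree meets at most $(5M)^d$ of the boxes $B(z,M)$. Therefore
$$\sum_z\mathbb P(F_z\setminus E)\le\alpha^{-1}U(5M)^d\,|\partial_{u'}\mathbb P(E)|.\tag{4.1}$$

(i) Let $u'\le u$, $O=V_L^{u'}\cup W\cup Z(r,\zeta')$ and $E=\{O\in\mathcal C\}$. Then
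$$\partial_{\zeta'}\mathbb P(E)=\sum_z\mathbb P(O\notin\mathcal C,\ O\cup B(z,r)\in\mathcal C).$$
For $x,y\in B_{r+1}$, let $F_z^{x,y}$ be the event that $z+x$ lies in $B_a$ or is connected to it in $O$, and that $z+y$ lies in $\partial B_N$ or is connected to it in $O$. If $O\notin\mathcal C$ and $O\cup B(z,r)\in\mathcal C$, then some $F_z^{x,y}$ occurs. To see this, consider the first and last visits of a crossing path to $B(z,r)$.

For each pair $x,y$, apply (4.1) with $H_z=\{z+x\leftrightarrow z+y\text{ in }V_L^{u'}\cap B(z,M)\}$. We obtain $\zeta\,\partial_{\zeta'}\mathbb P(E)\le\varepsilon|\partial_{u'}\mathbb P(E)|$. Integrate along the segment from $(u',\zeta')=(u,\zeta)$ to $(u-\varepsilon,0)$.

(ii) Let $u'\ge u$, $O=V_L^{u'}\setminus Z(r,\zeta')$ and $E=\{O\notin\mathcal C\}$. Take
$$F_z=\{O\setminus B(z,r)\notin\mathcal C\},\qquad H_z=\{B(z,r)\not\leftrightarrow\partial B(z,M)\text{ in }V_L^{u'}\}.$$
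A crossing path has diameter at least $2M$, so $F_z\cap H_z\subset E$. The left side of (4.1) is now exactly $\partial_{\zeta'}\mathbb P(E)$. Integrate from $(u,\zeta)$ to $(u+\varepsilon,0)$. ∎

## 5. The threshold for fast decay

Let $\theta_N(u)=\mathbb P(V^u\in\mathcal C(0,N))$ and $\kappa=10d^2$, and define
$$u_{**}=\inf\{u:\ \theta_N(u)\le N^{-d}\text{ for infinitely many }N\}.$$

**Lemma 9.** *(a) If $u>u_{**}$, then $\theta_N(u)\le Ce^{-N^c}$.*

*(b) If $u<u_{**}$, then for large $L$, all $u'\in(1/L,u]$ and all crossing events $\mathcal C$,*
$$\mathbb P\big(V_L^{u'}\cup Z(\rho_L+1,L^{-\kappa})\in\mathcal C\big)\le\mathbb P\big(V_L^{u'-1/L}\in\mathcal C\big).$$

*Proof.* (a) We use the usual sprinkled renormalization. Let $p(N,u')=\mathbb P(V^{u'}\in\mathcal C(N,2N))$, so that $p(N,u')\le CN^{d-1}\theta_N(u')$. There is thus $u_0<u$ with $\liminf_Np(N,u_0)=0$.

A path from $B_{20N}$ to $\partial B_{40N}$ realizes two translates of $\mathcal C(N,2N)$. They are centred at points of $N\mathbb Z^d$ lying on $\partial B_{20N}$ and $\partial B_{30N}$ respectively. For $\sqrt N/4<L\le\sqrt N/2$, these two events are independent in the soup at scale $L$. Using Corollary 3 twice, we get
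$$p(20N,u'+2\eta_L)\le C_0\big(p(N,u')+e^{-N^{c_1}}\big)^2+e^{-N^{c_1}}.\tag{5.1}$$

We may assume $20^{c_1}\le2$. Set $a_j=\exp(-20^{c_1j})/(8C_0)$ and $N_j=20^jN_0$. Choose $N_0$ large such that $p(N_0,u_0)\le a_0$, such that $e^{-N_j^{c_1}}\le a_{j+1}/2$ for all $j$, and such that the level increments in (5.1) sum to less than $u-u_0$. Induction gives $p(N_j,u)\le a_j$. Finally, $\theta_N(u)\le p(N_j,u)$ for $N\ge2N_j$.

(b) Fix $u_1\in(u,u_{**})$. Then $\theta_N(u_1)\ge cN^{-d}$ for all $N\ge1$. By symmetry, some point with first coordinate $N$ is connected to $0$ in $V^{u_1}\cap B_N$ with probability at least $cN^{-2d}$.

As in [C], reflection and the Harris inequality connect $0$ to $2Ne_1$ inside $B_N\cup B(2Ne_1,N)$ with probability at least $cN^{-4d}$. For an odd distance, require one more vacant site. Treating the coordinates one at a time, we get for $r\ge2$ and $x,y\in B_{r+1}$
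$$\mathbb P(x\leftrightarrow y\text{ in }V^{u_1}\cap B_{3r})\ge cr^{-4d^2}.$$

Take $r=\rho_L+1$. Corollary 3 transfers this bound to $V_L^{u'}$. Apply Lemma 8(i) with $M=3r$, $\varepsilon=1/L$ and $\alpha=cL^{-8d^2}$, noting that $8d^2+6d+1<\kappa$. ∎

## 6. A finite-size criterion for percolation

Put $M_L=L^{\kappa+2}$ and $q_L(u)=\mathbb P(V^u\notin\mathcal C(\rho_L,M_L))$.

**Proposition 10.** *Suppose that $0<u<u_{**}$, and that $q_L(u)\le M_L^{-2d}$ for infinitely many $L$. Then the bound of Theorem 1(b) holds at every level below $u$.*

*Proof.* Let $L$ be large, and write $\rho=\rho_L$, $M=M_L$ and $n=M/16$. Suppose that $u'\in[u/2,u]$ satisfies $q_L(u')\le M^{-2d}$. Set
$$V=V_L^{u'-\eta_L},\qquad Z=Z(\rho+1,L^{-\kappa}),\qquad O=V\cup Z.$$
Call a cluster of $V\cap B_{8n}$ *long* if it meets $\partial B_{8n}$. Call the origin *good* if the following hold.

1. For every $x\in B_{8n}$, we have $B(x,\rho)\leftrightarrow\partial B(x,M)$ in $V$.
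2. All long clusters meeting $B_{3n}$ are connected to each other through long clusters and boxes of $Z$ centred in $B_{7n}$.

*Step 1: the origin is likely to be good.* By Corollary 3, condition 1 fails with probability at most $(2M)^dq_L(u')+\mathrm{neg}$. Fix $V$ satisfying condition 1. Every point of $B_{7n}$ is then within distance $\rho$ of a long cluster. We adapt the merging argument of Benjamini and Tassion [BT].

Split $Z$ into $j_0=\lceil d\log_2(2M)\rceil$ independent layers of equal intensity. Put $w=\lfloor4n/j_0\rfloor$ and $n_j=7n-jw$. Link two long clusters if both meet a box centred in $B_{7n}$ from the first $j$ layers. Call the resulting equivalence classes *$j$-classes*. Let $K_j$ be the number of $j$-classes meeting $B_{n_j}$, so that $K_0\le(2M)^d$.

Suppose that at least two $j$-classes meet $B_{n_{j+1}}$, and let $\Gamma$ be one of them. For $n_{j+1}\le i\le n_j-\rho$, the connected set $\partial B_i$ meets both $\Gamma$ and another class. Label each point of $\partial B_i$ by a class within distance $\rho$, using the point's own class if it has one. Some point $x$ labelled $\Gamma$ has a neighbour with a different label. Then $B(x,\rho+1)$ meets $\Gamma$ and another $j$-class that meets $B_{n_j}$.

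There are at least $w-\rho$ such points $x$. Layer $j+1$ misses all of them with probability at most $\exp(-(w-\rho)L^{-\kappa}/j_0)\le e^{-L}$. If this happens for no $j$ and no $\Gamma$, then $K_{j+1}\le\max(1,K_j/2)$ for every $j$. In that case $K_{j_0}=1$ and condition 2 holds. So the origin is bad with probability at most
$$p=(2M)^dq_L(u')+e^{-L^c}.$$

*Step 2: passing to a larger scale.* Define goodness of the points $nz$, for $z\in\mathbb Z^2\times\{0\}^{d-2}$, by translation. As a field indexed by $z$, goodness has a range of dependence bounded independently of $L$. If two neighbouring points are good, a path supplied by condition 1 joins the two connected sets supplied by condition 2.

By the planar Peierls argument, the probability that no $z\in[-j,j]^2$ lies in an infinite good cluster is at most $p^{c(j+1)}$. We use this with $j=M$ and with $j=0$. We then pass from $O$ to $V^{u'-3\eta_L}$ by Lemma 9(b) and Corollary 3. Writing $L^+=M$, we obtain
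$$q_{L^+}(u'-3\eta_L)\le e^{-L^c},\tag{6.1}$$
and, for every $a\le3n$,
$$\mathbb P\big(V^{u'-3\eta_L}\in\mathcal C(a,M_{L^+})\big)\ge\mathbb P\big(V^{u'}\in\mathcal C(a,M_L)\big)-p^c-e^{-L^c}.\tag{6.2}$$
For (6.2) we used that a path in $V$ from $B_a$ to $\partial B_M$ produces a long cluster meeting $B_{3n}$.

*Step 3: iteration.* Choose $L_0$ large with $q_{L_0}(u)\le M_{L_0}^{-2d}$. Set $u_0=u$, $L_{i+1}=M_{L_i}$ and $u_{i+1}=u_i-3\eta_{L_i}$. By the choice of $L_0$, the limit $u_\infty$ can be made as close to $u$ as we wish.

By (6.1) and induction, $q_{L_i}(u_i)\le e^{-L_i^{c}}\le M_{L_i}^{-2d}$ for all $i\ge1$. Apply (6.2) with $a=\rho_{L_i}$ at all scales $L_j$ with $j\ge i$. This gives
$$\mathbb P(B_{\rho_{L_i}}\not\leftrightarrow\infty\text{ in }V^{u_\infty})\le Ce^{-L_i^c}.$$
Since $L_{i+1}$ is a fixed power of $L_i$, the bound for all radii follows by monotonicity. ∎

## 7. Sharpness for the finite-range soups

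In this section $L$ is fixed, and constants may depend on it.

**Proposition 11.** *Let $u>0$.*

*(a) If $V^u_L$ does not percolate, then $\mathbb P(V_L^{u'}\in\mathcal C(0,N))\le Ce^{-cN}$ for every $u'>u$.*

*(b) If $V^u_L$ percolates, then $\mathbb P(B_r\not\leftrightarrow\infty\text{ in }V_L^{u'})\le Ce^{-cr}$ for every $u'\in(0,u)$.*

*Proof of (a).* We follow [DRT]. The soup is described by independent Bernoulli variables, one for each possible range $S$. There are finitely many ranges up to translation. Let $t_N(u')=\mathbb P(V_L^{u'}\in\mathcal C(0,N))$.

Choose $j$ uniformly in $\{1,\dots,N\}$ and explore the vacant clusters of $\partial B_j$ in $B_N$. This determines the event. It reveals any given $S$ with probability at most $CN^{-1}\sum_{i<N}t_i$.

The OSSS inequality [OSSS] bounds the variance of the event by a constant times $\sum_S\mathbb P(S\text{ is revealed})\,\mathbb P(S\text{ is pivotal})$. Together with Russo's formula and $t_N\le t_0<1$, this gives
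$$-t_N'\ge c\,\frac{N\,t_N}{\sum_{i<N}t_i}$$
on compact intervals of positive levels. By [DRT, Lemma 3.1], such an inequality yields a threshold above which $t_N$ decays exponentially and below which $\lim_N t_N>0$. This proves (a).

*Proof of (b).* We use the method of Grimmett and Marstrand [GM], with sprinkled boxes as seeds. Put $V=V_L^u$ and $r_0=2L^2+2$.

Every box is vacant with positive probability, so Lemma 8(i) applies to any radius. Hence there are $\zeta_1>0$ and, for each $k$, a number $\zeta_2(k)>0$ such that crossing events are no more likely for
$$O=V\cup Z(r_0,\zeta_1)\cup Z(k,\zeta_2(k))$$
than for $V_L^{u'}$.

We will find $n\geq\max(k,r_0)$ such that, with positive probability, $B_{k+1}\leftrightarrow\infty$ in $O\cap\mathbb S$, where $\mathbb S=\mathbb Z^2\times[-11n,11n]^{d-2}$. This suffices, because the translates of this event by multiples of $30ne_3$ are independent.

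A *facet* of $B_n$ is an image of $\{n\}\times[0,n]^{d-1}$ under a symmetry of $B_n$. By the Harris inequality, every facet $F$ and every $n>k$ satisfy
$$\mathbb P(B_k\not\leftrightarrow F\text{ in }V\cap B_n)\le\gamma_k:=\mathbb P(B_k\not\leftrightarrow\infty\text{ in }V)^{1/(d2^d)}.\tag{7.1}$$
By ergodicity, $\gamma_k\to0$. We will choose $k$, then an integer $n_1$, and then $n>k$ with $n\ge6d\,n_2$, where $n_2=n_1+r_0$.

*The exploration.* At each site, split both Poisson processes of box centres into $j_1=600d$ independent layers of equal intensity. To *sprinkle* a region means to add the next unused layer at each of its sites.

At any time, let $\Gamma$ be the cluster of $B_k$ in the intersection of $\mathbb S$ with the union of $V$, $B_k$ and the boxes added so far. If $\Gamma$ becomes infinite, we declare all further moves successful. Otherwise, the history is determined by the added boxes and the trees within distance $1$ of $\Gamma$. The remaining trees still form a Poisson process. Consequently, given the history, $V$ has its unconditioned law on $\{y:\operatorname{dist}(y,\Gamma)\ge r_0\}$.

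*One move.* Suppose that $B(x,k)\subset\Gamma$, and that $|x-t|\le8n$ for some $t\in5n\mathbb Z^2\times\{0\}^{d-2}$. Let $F$ be a facet of $B(x,n)$. A *move* sprinkles $B(t,10n)$, first with boxes of radius $r_0$ and then with boxes of radius $k$. It *succeeds* if afterwards $\Gamma$ contains a box $B(x',k)$ with $\operatorname{dist}(x',F)\le n_2$. We show that its conditional failure probability can be made at most $1/(50d)$.

Suppose first that $\operatorname{dist}(\Gamma,F)>r_0$. Let $W$ be the set of $y\in B(x,n)$ with $\operatorname{dist}(y,\Gamma)=r_0$ that have a neighbour connected to $F$ in
$$V\cap\{z\in B(x,n):\operatorname{dist}(z,\Gamma)>r_0\}.$$
With $\Gamma$ fixed, we may compute the law of $W$ in an unconditioned soup. There, independently of $W$, each site at distance $r_0$ from $\Gamma$ carries a one-vertex tree with some probability $p_0>0$. If all sites of $W$ do, then $B(x,k)$ is not connected to $F$ in $V\cap B(x,n)$. So (7.1) gives $\mathbb Ep_0^{|W|}\le\gamma_k$.

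By Jensen's inequality, the first sprinkling misses $W$ with probability
$$\mathbb Ee^{-\zeta_1|W|/j_1}\le\gamma_k^c,$$
where $c$ does not depend on $k$ or $n$. Choose $k$ so that this is at most $1/(100d)$. A box of radius $r_0$ centred in $W$ joins $\Gamma$ to $F$.

We may now assume that $\Gamma$ contains a point $y$ within distance $r_0$ of $F$. Since $\Gamma$ is connected and contains $x$, it has at least $n_1$ points in $B(y,n_1)$. The second sprinkling misses them with probability at most $e^{-n_1\zeta_2(k)/j_1}$. Choose $n_1$ so that this too is at most $1/(100d)$.

*Steering.* Say that $t\in5n\mathbb Z^2\times\{0\}^{d-2}$ is *reached* once we have produced a box $B(x,k)\subset\Gamma$ with $|x-t|\le2n$. Initially the origin is reached.

To try an edge from a reached point to a neighbour $t$, make six moves for each coordinate $i=1,\dots,d$, replacing $x$ by $x'$ after each move. In each move, use the facet normal to $e_i$ that points from $x$ towards $t$ in every coordinate.

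A successful move raises each quantity $\max(|x_j-t_j|,n)$ by at most $n_2$. It also replaces $|x_i-t_i|$ by at most $\max(|x_i-t_i|-n,n)+n_2$. We start with $|x-t|\le7n$. So $|x-t|\le8n$ throughout, and $|x-t|\le n+6dn_2\le2n$ at the end.

Try edges from reached points to unreached points one at a time, each at most once. A site is sprinkled in at most $25\cdot4\cdot6d=j_1$ moves, so the layers never run out. Given the past, each try succeeds with probability at least $1-6/50>1/2$. By comparison with bond percolation on $\mathbb Z^2$, the cluster grows without bound with positive probability. ∎

## 8. Proof of Theorem 1

We claim that for every $0<u<u_{**}$,
$$q_L(u)\le M_L^{-2d}\quad\text{for infinitely many }L.\tag{8.1}$$
Given this claim, Proposition 10 yields bound (b) at all levels below $u_{**}$. Lemma 9(a) yields bound (a) at all levels above $u_{**}$. Together they force $u_*=u_{**}$, and the theorem follows.

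Suppose that (8.1) fails at some $u_0<u_{**}$. Choose $u_1$ and $\varepsilon>0$ such that
$$\mathcal U=[u_1-4\varepsilon,u_1+4\varepsilon]\subset(u_0,u_{**}).$$
By Corollary 3, for all large $L$ and all $u\in\mathcal U$,
$$\mathbb P\big(V_L^u\notin\mathcal C(\rho_L,M_L)\big)\ge\tfrac12M_L^{-2d}.$$
So Lemma 8(ii) can absorb boxes of negligible intensity at the cost of raising the level by $1/L$.

Let $\{L',L''\}=\{L,2L\}$, let $Z$ be as in Theorem 2, and let $\mathcal C=\mathcal C(a,N)$ with $N-a\ge2M_{2L}$. Put $\delta=L^{-1/100}$. Apply Lemma 8(ii), Theorem 2 and Lemma 9(b), in that order. For levels in $\mathcal U$, they give
$$\mathbb P\big(V_{L''}^{u+3\delta+1/L}\in\mathcal C\big)\le\mathbb P\big(V_{L''}^{u+3\delta}\setminus Z\in\mathcal C\big)\le\mathbb P\big(V_{L'}^{u}\cup Z\in\mathcal C\big)\le\mathbb P\big(V_{L'}^{u-1/L}\in\mathcal C\big).\tag{8.2}$$
This inequality has no additive error, and its change of level is at most $\eta_L$.

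Fix $L_0$ large, with $\sum_{j\geq0}\eta_{2^jL_0}\le\varepsilon$. For $N$ large and $a\le N/2$, iterate (8.2), in each direction, between $L_0$ and the largest $L$ with $4M_L\le N$. Then apply Corollary 3 at that scale, which is at least $cN^{1/(\kappa+2)}$. For $|u-u_1|\le2\varepsilon$ we obtain
$$\mathbb P\big(V_{L_0}^{u+\varepsilon}\in\mathcal C(a,N)\big)-e^{-N^c}\ \le\ \mathbb P\big(V^u\in\mathcal C(a,N)\big)\ \le\ \mathbb P\big(V_{L_0}^{u-\varepsilon}\in\mathcal C(a,N)\big)+e^{-N^c}.\tag{8.3}$$

There are two cases.

- **$V_{L_0}^{u_1}$ does not percolate.** Proposition 11(a) and the upper bound in (8.3) give $\theta_N(u_1+2\varepsilon)\le Ce^{-N^c}$. This contradicts $u_1+2\varepsilon<u_{**}$.
- **$V_{L_0}^{u_1}$ percolates.** Proposition 11(b) and the lower bound in (8.3) give $q_L(u_0)\le q_L(u_1-2\varepsilon)\le Ce^{-L^c}$. This contradicts the failure of (8.1) at $u_0$.

Hence (8.1) holds, and Theorem 1 is proved. ∎

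## References

[BT] I. Benjamini, V. Tassion, *Homogenization via sprinkling*, Ann. Inst. H. Poincaré Probab. Statist. 53 (2017).

[C] R. Cerf, *A lower bound on the two-arms exponent for critical percolation on the lattice*, Ann. Probab. 43 (2015).

[DGRS] H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo, *Equality of critical parameters for percolation of Gaussian free field level-sets*, arXiv:2002.07735.

[DGRST] H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo, A. Teixeira, *Phase transition for the vacant set of random walk and random interlacements*, arXiv:2308.07919. Companion papers: *Finite range interlacements and couplings*, arXiv:2308.07303, and *A characterization of strong percolation via disconnection*.

[DRT] H. Duminil-Copin, A. Raoufi, V. Tassion, *Sharp phase transition for the random-cluster and Potts models via decision trees*, Ann. of Math. 189 (2019).

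[GM] G. Grimmett, J. Marstrand, *The supercritical phase of percolation is well behaved*, Proc. Roy. Soc. London A 430 (1990).

[LP] G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.

[OSSS] R. O'Donnell, M. Saks, O. Schramm, R. Servedio, *Every decision tree has an influential variable*, FOCS 2005.

[PT] S. Popov, A. Teixeira, *Soft local times and decoupling of random interlacements*, arXiv:1212.1605.

[PZ] E. B. Procaccia, Y. Zhang, *Connectivity properties of Branching Interlacements*, ALEA 16 (2019), 279–314.

[S] B. Schapira, *Non triviality of the percolation threshold and Gumbel fluctuations for Branching Interlacements*, arXiv:2504.07525.

[V] L. Vanhaelewyn, *Multipoint connectivity in the branching interlacement process*, arXiv:2605.09459.

[Z1] Q. Zhu, *On the critical branching random walk I: Branching capacity and visiting probability*, preprint, 2016.

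[Z2] Q. Zhu, *Branching interlacements and tree-indexed random walks in tori*, arXiv:1812.10858.
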